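\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\widetilde{O}_k}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\mD}{\mathbf{D}}
\newcommand{\mH}{\mathbf{H}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mK}{\mathbf{K}}
\newcommand{\mM}{\mathbf{M}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\mQ}{\mathbf{Q}}
\newcommand{\mR}{\mathbf{R}}
\newcommand{\mU}{\mathbf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Ex}{Ex}
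\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}

\title{High Accuracy Multi-Commodity Flow\\ in Nearly Linear Time on Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Single-commodity flows on dense graphs can be computed in nearly linear time. For two or more commodities, such a bound was known only at low accuracy. The best high accuracy bound, due to van den Brand and Zhang \cite{BZ23}, is at least $\sqrt m\,n^{\omega-1/2}$ on a graph with $n$ vertices and $m$ edges. On dense graphs this would be $n^{2.5}$ even if the matrix multiplication exponent $\omega$ were $2$.

We give a randomized algorithm that solves minimum cost $k$-commodity flow on directed graphs to additive error $\epsilon$ with
\[
n^2\cdot\poly\big(k,\log(nCU/\epsilon)\big)
\]
arithmetic operations, where $C$ and $U$ bound the costs and capacities. For constant $k$ this is nearly linear on dense graphs, and hence optimal there up to polylogarithmic factors. The algorithm does not use fast matrix multiplication.

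Instead of taking $\sqrt m$ steps along a central path, we halve the duality gap in each of logarithmically many phases. In a phase, expander decompositions replace the edges by a fixed system of about $n$ coordinates, and a stochastic process on these coordinates solves only about $\sqrt n$ linear systems, all in the same matrix.
\end{abstract}

\tableofcontents

\section{Introduction}

In a multi-commodity flow problem, $k$ flows compete for the edge capacities of one directed graph $G=(V,E)$. Each flow has its own demands and edge costs, and we want to meet all demands at minimum total cost. In the maximum throughput variant, each commodity has a source and a sink, and we maximize the total amount routed.

When a $\poly(1/\epsilon)$ dependence on the error is acceptable, the throughput problem can be solved in almost linear time \cite{CGS25}. For one commodity the same holds at high accuracy, that is, with polylogarithmic dependence on $1/\epsilon$. This was shown first for dense graphs \cite{BLL21} and then for all graphs \cite{CKL22}. With two commodities, however, the high accuracy problem is as hard as general linear programming \cite{Ita78,DKZ22}, and its Newton systems are as hard as general linear systems \cite{KZ20}.

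Van den Brand and Zhang \cite{BZ23} observed that these reductions produce sparse graphs. They used expander decompositions to beat general LP solvers on denser graphs. Their bound, like all earlier ones, is still polynomially larger than the input size at every density. This leaves the following question.
\begin{center}
\emph{Can multi-commodity flow on dense graphs be solved to high accuracy in nearly linear time?}
\end{center}
We show that it can. The known hardness of the problem thus depends on the number of vertices only: going from $n$ edges to $n^2$ edges costs our algorithm nothing.

\subsection{High Accuracy Results}

The table lists the known bounds for constant $k$, without logarithmic factors. The bounds of \cite{CLS19} and \cite{BZ23} have further terms that depend on rectangular matrix multiplication. We omit those terms, and use the recent bound $\omega\le 9/4$ \cite{Ope26} in the last column.
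\begin{center}
\begin{tabular}{lll}
\hline
Reference & Operations & For $m=\Theta(n^2)$\\
\hline
Kapoor and Vaidya \cite{KV96} & $\sqrt m\,n^2$ & $n^3$\\
Lee and Sidford \cite{LS14,LS15} & $m^{2.5}$ & $n^5$\\
Cohen, Lee and Song \cite{CLS19} & $m^\omega$ & $n^{4.5}$\\
van den Brand and Zhang \cite{BZ23} & $\sqrt m\,n^{\omega-1/2}$ & $n^{2.75}$\\
This paper & $n^2$ & $n^2$\\
\hline
\end{tabular}
\end{center}

\begin{theorem}\label{thm:mincost}
Consider a feasible $k$-commodity instance on an $n$-vertex directed graph without parallel edges, with integer capacities $u\in[1,U]^E$, costs $c_1,\dots,c_k\in[-C,C]^E$ and demands $d_1,\dots,d_k\in[-U,U]^V$, where $C\ge1$. Let $0<\epsilon\le1$. There is a randomized algorithm that uses
\[
n^2\cdot\poly\big(k,\log(nCU/\epsilon)\big)
\]
arithmetic operations and with high probability returns $f_1,\dots,f_k\in\R^E_{\ge0}$ such that
\[
\sum_{i}f_i\le u,\qquad \sum_i c_i^\top f_i\le\OPT+\epsilon,\qquad \sum_i\|\mB^\top f_i-d_i\|_1\le\epsilon .
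\]
Here $\mB$ is the edge-vertex incidence matrix.
\end{theorem}

\begin{theorem}\label{thm:throughput}
Given such a graph with $k$ source-sink pairs, one can compute with high probability a feasible $k$-commodity flow whose throughput is within $\epsilon$ of the maximum, using $n^2\cdot\poly(k,\log(nU/\epsilon))$ arithmetic operations.
\end{theorem}

The error guarantees are those of \cite{BZ23}. On dense graphs the exponent $2$ cannot be lowered, because the input has size $\Omega(n^2)$. On sparse graphs it matches the cost of conjugate gradients for one sparse linear system. By \cite{DKZ22}, a lower exponent there would give a subquadratic solver for polynomially bounded sparse linear systems, and none is known.

The results have three limitations. The algorithm is randomized, while that of \cite{BZ23} is deterministic. We do not optimize the exponent of $k$, so for large $k$ the earlier bounds can be smaller. Finally, we count operations on real numbers, as the bounds in the table do, and we claim no bound on bit complexity. The block Krylov solver that we use (Lemma~\ref{lem:krylov}) relies on exact arithmetic. If it is replaced by explicit matrix inversion, the number of operations becomes $n^{2.5}\poly(k,\log(nCU/\epsilon))$.

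\subsection{Techniques}

The algorithm of \cite{BZ23} has two bottlenecks. It takes $\sqrt m$ interior point steps, and it maintains the inverse of a dense $kn\times kn$ matrix that changes in every step. We remove both.

\paragraph{Long steps with one matrix.}
We halve the duality gap in a single phase, during which the matrix does not change. The phase needs about $\sqrt n$ solves in this matrix. Multiplying the matrix by a vector costs about $n$ operations. A block Krylov method \cite{EGG07} therefore preprocesses it in about $n^2$ operations and then answers each solve in about $n^{1.5}$, which fits the budget exactly.

\paragraph{Dictionaries.}
The matrix comes from what we call a dictionary. It consists of about $n$ linear functions of the vertex potentials, such that each edge constraint involves only two of them. Having a dictionary is our substitute for being close to the central path. We build it from static expander decompositions, and restore it after each phase by a doubling argument.

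\subsection{Related work}

\paragraph{Flows and linear programs.}
The closest work is \cite{BZ23}. As it does, we eliminate the capacity constraints edge by edge (an idea of \cite{KV96}), and reduce to single-commodity structure through differences of the potentials of two commodities. Centering potentials within an expander is the idea behind the heavy hitter structure of \cite{BLN20}. Our dictionary is also a congestion approximator in the sense of \cite{She13}. Lee and Sidford \cite{LS14} introduced weights that make iteration counts depend on the rank; we do not use their barrier. Jiang, Li, Sidford and Zhang \cite{JLSZ26} obtain nearly linear time for dense sums of convex functions of two variables. The dual of $k$-commodity flow has $2k$ variables per term, so that result does not cover it.

\paragraph{First order methods.}
Our inner process combines known devices. They are accelerated stochastic mirror descent \cite{Lan12}, a hyperbolic mirror map \cite{GHS20}, and sampling by exponential weights \cite{GK95}. The subspace constraint is coupled to the process through wave variables, which control theory uses to keep delayed feedback stable \cite{AS89,NS91}. They are closely related to Douglas--Rachford splitting \cite{LM79}. Splitting methods have been run inside barrier methods before \cite{LMYZ18}, with polynomial dependence on $1/\epsilon$. Our doubling argument is in the spirit of Clarkson's reweighting \cite{Cla95}.

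\paragraph{Sparse linear systems.}
We use the block projections of Eberly et al.\ \cite{EGG07}. Kelner \cite{Kel26} recently solved a single sparse system in nearly quadratic bit complexity. We need $\sqrt n$ adaptively chosen right-hand sides within that budget.

\subsection{Organization}
Section~\ref{sec:overview} sets up the linear program and outlines the proof. Section~\ref{sec:dynamics} analyzes the stochastic process, without reference to flows. Section~\ref{sec:step} uses it to halve the duality gap. Section~\ref{sec:algorithm} constructs the dictionaries and proves the main results. The two cited algorithmic tools are stated in Appendix~\ref{sec:appendix}.

\subsection{Preliminaries}
An operation is an addition, subtraction, multiplication, division or comparison of reals, or drawing a uniform number from $[0,1]$. Let $\Lambda=\lceil c_0\log_2(2knCU/\epsilon)\rceil$ for a large absolute constant $c_0$. The notation $\tO$ hides factors $(k\Lambda)^{O(1)}$. We may assume $k,\Lambda\le n$, since otherwise any polynomial time LP solver meets our bounds. Any fixed polynomial in $n,k,C,U,\Lambda,1/\epsilon$ is then at most $2^\Lambda$, once $c_0$ is large enough. Inequalities and absolute values of vectors are entrywise.

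Let $\ex(t)=0$ for $t\le0$. For $t\ge0$, let $\ex$ interpolate the values $2^j-1$ linearly between consecutive integers $j$. Put $\Ex(t)=\int_{-\infty}^t\ex$. Then
\begin{equation}\label{eq:ex}
t\le\tfrac12+\Ex(t),\qquad \ex'(t)\le1+\ex(t),\qquad 2^t-1\le\ex(t)\le1+2\Ex(t).
\end{equation}
For $t\ge0$, the first inequality follows from $\Ex(t)\ge t^2/2$, and the last follows by integrating the second and using the first. Also $1+\ex(t+1)=2(1+\ex(t))$ for $t\ge0$.

\section{Technical Overview}\label{sec:overview}

\subsection{$k$-Commodity LP}\label{sec:lp}
In Section~\ref{sec:initial} we add a root $v_0$ with edges to and from every vertex of $V$. Until then we assume that this has been done. So $m=|E|\le n(n+1)$, every vertex meets at most $2n$ edges, and $1\le u_e\le2^\Lambda$. The incidence matrix $\mB$ has no column for $v_0$ and has full column rank.

We treat unused capacity as a commodity $0$ of cost $0$. For potentials $y=(y_1,\dots,y_k)\in\R^{kn}$, put $y_0=0$ and $(\cB y)_{e,i}=(\mB y_i)_e$ for $0\le i\le k$. All potentials are $0$ at $v_0$. A \emph{feasible pair} consists of $x,s\in\R_{\ge0}^{E\times\{0,\dots,k\}}$ with
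\[
\cB^\top x=d,\qquad \sum_ix_{e,i}=u_e,\qquad s_{e,i}=c_{e,i}-(\cB y)_{e,i}-z_e
\]
for some $y$ and $z$, which are stored with the pair. Its \emph{gap} is $x^\top s=c^\top x-d^\top y-u^\top z$, and this bounds $c^\top x-\OPT$. We call $\delta$ \emph{balanced} if $\sum_i\delta_{e,i}=0$ for each $e$. If $(x,s)$ and $(x',s')$ are feasible pairs, then $(x'-x)^\top(s'-s)=0$.

The next definition uses an integer $W=\tO(n)$ with $W\ge2n$, which is fixed in \eqref{eq:W}.

\begin{definition}\label{def:centered}
A feasible pair with $x,s>0$ is \emph{$\mu$-centered} if $x^\top s\le W\mu$ and it comes with a \emph{dictionary}. This is a pair of matrices $\mR\in\R^{N\times kn}$ and $\mA\in\R^{(k+1)m\times N}$, with $N\le W$, such that the following hold.
\begin{enumerate}[label=(D\arabic*),nosep]
\item For all $y$ and $e$, the number $(\mA\mR y-\cB y)_{e,i}$ does not depend on $i$.
\item Row $(e,i)$ of $\mA$ has at most two nonzero entries and $\ell_1$-norm at most $s_{e,i}$. Each column is nonzero only in rows that belong to at most $2n$ edges.
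\item Given $\eta$ with $\|\eta\|_\infty\le\mu$, one can compute in $\tO(n^2)$ operations a balanced $\delta$ with $\cB^\top\delta=\mR^\top\eta$ and $|\delta|\le x$.
\item Products with $\mR$ and $\mR^\top$ take $\tO(n)$ operations.
\end{enumerate}
\end{definition}

By (D1), $\mR^\top\mA^\top\delta=\cB^\top\delta$ for balanced $\delta$. Also, $\mR y=0$ forces $(\cB y)_{e,i}=(\cB y)_{e,0}=0$ and hence $y=0$. So $\mR^\top\mR$ is positive definite.

Think of $q=\mR y$ as new coordinates. By (D2), a small $\ell_\infty$ error in $q$ is absorbed by the slack $s$. By (D3), a small $\ell_\infty$ error in the demands, written in these coordinates, is absorbed by the flow $x$. So halving the gap needs only low accuracy, provided that errors are measured in $\ell_\infty$.

\subsection{Long Steps and Algebraic Techniques}
We smooth the dual objective into a positive function $\Phi(q)$ with $\Phi(0)=O(W)$. We want $q$ in the subspace $L=\operatorname{range}(\mR)$ with gradient in $L^\perp$. To find it, we simulate a damped particle in the potential $\Phi$, whose total energy stays $\tO(W)$. The simulation has $\tO(W)$ steps, and each step samples $\tO(W)$ edges on average. The particle travels an $\ell_1$-distance of only $\tO(W)$, so the sampling probabilities can be updated lazily.

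The difficulty is that we can project onto $L$ only $\tO(\sqrt W)$ times. Most coordinates therefore learn of the constraint with a delay. Wave variables ensure that this delay never creates energy. They also show that a delayed coordinate must hold energy $\sqrt W$ in order to accumulate an error of $1$. When this happens, we discard that energy and make the coordinate \emph{fast}, which means that it is updated in every step. Only $\tO(\sqrt W)$ coordinates ever become fast. Their block of the projection matrix has $\tO(W)$ entries, so we can apply it in every step.

\subsection{Single-Commodity Techniques}
On each edge we pick a pivot commodity that carries much flow. Exchanging commodity $i$ against the pivot is a single-commodity flow. We decompose the resulting graphs into expanders. The centered potentials in the expanders form $\mR$, and routing in the expanders gives (D3).

Condition (D2) then asks each slack to exceed a scale $\rho_{e,i}$ that depends on $x$. This is circular, because raising the slacks changes $x$. We resolve it by asking the long step for more: for every $(e,i)$, it must either produce the required slack or double the flow accumulated so far. A flow can double only $O(\Lambda)$ times. The average of $O(\Lambda)$ long steps, all made with the old dictionary, is therefore centered again.

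\section{Gradient Dynamics on a Subspace}\label{sec:dynamics}

Call a differentiable convex function $\phi:\R^N\to\R_{>0}$ \emph{regular} if, for all $q$ and $\delta$,
\[
\phi(q+\delta)\le e^{\|\delta\|_\infty}\phi(q),\qquad\text{and}\qquad
\phi(q+\delta)\le\phi(q)+\nabla\phi(q)^\top\delta+\phi(q)\|\delta\|_\infty^2\ \text{ when }\|\delta\|_\infty\le1 .
\]
The first condition implies $\|\nabla\phi(q)\|_1\le\phi(q)$. Sums of regular functions are regular.

\begin{theorem}\label{thm:dynamics}
Let $L\subseteq\R^N$ be a subspace with orthogonal projection $\mP$. Let $\Phi=\sum_{e\in E}\phi_e$, where each $\phi_e$ is regular, depends on $\tO(1)$ coordinates, and can be evaluated with its gradient in $\tO(1)$ operations. Let $M\ge\max(N,\Phi(0))$ be an integer such that each coordinate appears in at most $M$ of the $\phi_e$. Let $0<\gamma\le1$ satisfy $1/\gamma=\tO(1)$ and $M/\gamma\le2^\Lambda$.

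There is a random process with $T=\tO(M)$ steps that generates points $q_t$ and multipliers $r_{t,e}$. The point $q_t$ is determined by the steps before $t$. Conditioned on those steps, the $r_{t,e}$ are independent, and
\begin{equation}\label{eq:multipliers}
\mathbb E\,r_{t,e}=1,\qquad 0\le r_{t,e}\le\gamma^2T/\Lambda,\qquad \Var r_{t,e}\le1/\phi_e(q_t).
\end{equation}
Write $g_t=\nabla\Phi(q_t)$ and $\tilde g_t=\sum_er_{t,e}\nabla\phi_e(q_t)$. With probability at least $0.9$, all of the following hold.
\begin{enumerate}[label=(\roman*),nosep]
\item We have $\Phi(q_t)\le\gamma^2T$ for all $t$, and $\frac1T\sum_tg_t^\top q_t\le\gamma M$.
\item The process returns $\hat q\in L$ with $\|\hat q-\frac1T\sum_tq_t\|_\infty\le\gamma$.
\item It returns $\eta$ with $\|\eta\|_\infty\le\gamma$ and $\frac1T\sum_t\tilde g_t-\eta\in L^\perp$.
\item It uses $\tO(M^2+|E|)$ operations and $\tO(\sqrt M)$ products with $\mP$. This includes listing the nonzero $r_{t,e}$.
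\end{enumerate}
\end{theorem}

We first define the process, then bound its energy, and finally implement it.

\subsection{The Process}
The parameters are
\[
\tau=\lceil10\Lambda/\gamma\rceil,\qquad \cE=2\tau M,\qquad h=\frac1{10^6\tau^4M},\qquad T=\frac\tau h,\qquad \lambda=\frac1{\lceil\sqrt M\rceil}.
\]
In particular $h\cE\le10^{-5}$ and $h\le\lambda/2$. Let $\mQ=2\mP-\mI$, which is symmetric and orthogonal. The state consists of a position $q$, a momentum $\theta$, and a velocity $\xi$ with $\xi_v=\operatorname{sgn}(\theta_v)\ex(|\theta_v|)$. It also contains two waves $a,b\in\R^N$, their accumulated errors $Z^a,Z^b\in\R^N$, a reference point $\bar q$, and a set $S$ of fast coordinates with complement $\bar S$. The steps are grouped into epochs.

\paragraph{Algorithm 1.} Start with $S=\emptyset$, $D=0$ and all vectors zero, including $\xi_{-1}$. For $t=1,\dots,T$:
\begin{enumerate}[nosep]
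\item Set $q_t=\big(q_{t-1}+h(2\xi_{t-1}-\xi_{t-2})\big)/(1+h)$. Set $\bar q_v\leftarrow q_{t,v}$ wherever $|q_{t,v}-\bar q_v|>1$.
\item Round $3\phi_e(\bar q)+\Lambda/(\gamma^2T)$ up to a power of two and cap it at $1$; call the result $\pi_e$. Independently for each $e$, let $r_{t,e}=1/\pi_e$ with probability $\pi_e$, and $r_{t,e}=0$ otherwise.
\item Find $\theta_t$ and its velocity $\xi_t$ from $\theta_t=\theta_{t-1}+h(a-\xi_t-\tilde g_t)$. This is one strictly increasing piecewise linear equation per coordinate.
\item Let $a^\out=\mQ b$ and $b^\out=2\xi_t-a$. Add $h(a^\out-a)$ to $Z^a$, and add $h(b^\out-b)$ to $Z^b$. Add $h\|(a^\out-a)_{\bar S}\|_2^2+h\|(b^\out-b)_{\bar S}\|_2^2$ to $D$.
\item Set $a_S\leftarrow a_S^\out$ and $b_S\leftarrow b_S^\out$.
\item If $D\ge1/\lambda$ or the epoch has lasted $\lfloor\lambda/(2h)\rfloor$ steps, end the epoch as follows. Set $D\leftarrow0$. For each $v\in\bar S$ with $\max(|Z^a_v|,|Z^b_v|)\ge1$, move $v$ to $S$ and set $a_v,b_v\leftarrow0$. For all other $v\in\bar S$, set $a_v\leftarrow Z^a_v/\lambda$ and $b_v\leftarrow Z^b_v/\lambda$.
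\end{enumerate}

\medskip
By regularity, $\phi_e(\bar q)$ and $\phi_e(q_t)$ are within a factor $3$ of each other. Hence
\begin{equation}\label{eq:pi}
\min\big(1,\phi_e(q_t)\big)\le\pi_e\le18\phi_e(q_t)+2\Lambda/(\gamma^2T),\qquad \pi_e\ge\Lambda/(\gamma^2T).
\end{equation}
Since $\Var r_{t,e}=1/\pi_e-1$, this gives \eqref{eq:multipliers}.

\subsection{Energy Bounds}
Let $\Sigma_t$ be the sum, over steps $1,\dots,t$, of $h(\|a^\out\|_2^2+\|b^\out\|_2^2-\|a\|_2^2-\|b\|_2^2)$, with the values from line~4. Let $\cD_t$ be the sum of all increments of $D$ in those steps.

\begin{lemma}\label{lem:waves}
After step $t$,
\[
\Sigma_t\ \ge\ h\big(\|a_S\|_2^2+\|b_S\|_2^2\big)+|S|/\lambda+\cD_t/2 .
\]
If $\Sigma_t\le4\cE$, then after step $t$ we have $h\|a\|_\infty\le1$, $\|Z^a\|_\infty,\|Z^b\|_\infty\le4$ and $|S|\le4\lambda\cE$, and at most $4\tau/\lambda+8\lambda\cE$ epochs have ended.
\end{lemma}
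\begin{proof}
We follow one entry $a_v$; the entries of $b$ behave in the same way. Consider an initial part of an epoch in which $v\in\bar S$. Here $a_v=Z/\lambda$ is constant, where $Z$ is the value of $Z^a_v$ at the start of the epoch. Put $\Delta=\sum h(a^\out_v-a_v)$ and $D_v=\sum h(a_v^\out-a_v)^2$, summed over this part. It has at most $\lambda/(2h)$ steps, so Cauchy--Schwarz gives $\Delta^2\le\lambda D_v/2$. The contribution of the entry to $\Sigma$ is therefore
\[
\sum h\big((a_v^\out)^2-a_v^2\big)=\frac{2Z\Delta}\lambda+D_v\ \ge\ \frac{(Z+\Delta)^2-Z^2}\lambda+\frac{D_v}2 .
\]
Sum this over epochs. While $v$ is slow, the entry has contributed at least $(Z^a_v)^2/\lambda$ plus half of its share of $\cD_t$. When $v$ becomes fast, $(Z_v^a)^2+(Z_v^b)^2\ge1$. From then on, by line~5, the further contributions telescope to $ha_v^2$, and the further changes of $Z_v^a$ telescope to $ha_v$. This proves the inequality.

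Now let $\Sigma_t\le4\cE$, so $\cD_t\le8\cE$ and $|S|\le4\lambda\cE$. A slow coordinate starts each epoch with $|Z^a_v|<1$, so $h|a_v|\le h/\lambda\le1$. Before the last step of the epoch we have $D<1/\lambda$, and so $|\Delta|\le1$. One further step changes $Z^a_v$ by at most $\sqrt{h\cD_t}\le1$. Thus $|Z^a_v|\le3$ up to the moment when $v$ becomes fast. For a fast coordinate $h|a_v|\le\sqrt{4h\cE}\le1$, so $|Z_v^a|\le4$. Finally, each completed epoch either has at least $\lambda/(4h)$ steps or adds at least $1/\lambda$ to $\cD_t$.
\end{proof}

Define $p_t=q_t+h(\xi_t-\xi_{t-1})$. Line~1 gives
\begin{equation}\label{eq:p}
q_t-p_{t-1}=h(\xi_{t-1}-q_t),\qquad p_t-p_{t-1}=h(\xi_t-q_t).
\end{equation}
The \emph{energy} is
\[
\Psi_t=\Phi(p_t)+K(\theta_t)+\Sigma_t/4,\qquad\text{where } K(\theta)=\sum_v\Ex(|\theta_v|).
\]
All three terms are nonnegative, $\nabla K(\theta_t)=\xi_t$, and $\Psi_0\le M$.

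\begin{lemma}\label{lem:energy}
If $\Psi_0,\dots,\Psi_{t-1}\le\cE$, then $\|\xi_{t-1}\|_1\le3\cE$, $\|q_t\|_1\le9\cE$, $\Phi(q_t)\le3\cE$, and
\[
\Psi_t-\Psi_{t-1}+h\,g_t^\top q_t\ \le\ h\,(g_t-\tilde g_t)^\top\xi_{t-1}+16\cE h^2\|g_t-\tilde g_t\|_2^2 .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:ex}, $\|\xi_j\|_1\le N+2K(\theta_j)\le3\cE$ for $j<t$. Line~1 forms convex combinations, so $\|q_t\|_1\le9\cE$. Then $\|q_t-p_{t-1}\|_\infty\le12h\cE\le1$ by \eqref{eq:p}, and so $\Phi(q_t)\le3\Phi(p_{t-1})\le3\cE$.

Next we bound the step. By \eqref{eq:pi}, $r_{t,e}\|\nabla\phi_e(q_t)\|_1\le\max(1,\phi_e(q_t))$. Each coordinate appears in at most $M$ terms, so $h\|\tilde g_t\|_\infty\le h(M+3\cE)\le1$. Lemma~\ref{lem:waves} gives $h\|a\|_\infty\le1$. Since $\theta_{t,v}$ and $\xi_{t,v}$ have the same sign, line~3 yields $|\theta_{t,v}|\le|\theta_{t-1,v}|+2$. On $[0,|\theta_{t-1,v}|+2]$, both $\ex$ and $\ex'$ are at most $4(2+2\cE)\le16\cE$, by \eqref{eq:ex}. With $\Delta=\xi_t-\xi_{t-1}$, we get $\|p_t-q_t\|_\infty=h\|\Delta\|_\infty\le19h\cE\le1$.

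We now bound the three parts of the energy. Use regularity between $q_t$ and $p_t$, convexity between $q_t$ and $p_{t-1}$, and \eqref{eq:p}:
\[
\Phi(p_t)-\Phi(p_{t-1})\le h\,g_t^\top(\xi_t-q_t)+3\cE h^2\|\Delta\|_2^2 .
\]
In each coordinate the velocity is increasing and $16\cE$-Lipschitz between $\theta_{t-1,v}$ and $\theta_{t,v}$. Hence
\[
K(\theta_t)-K(\theta_{t-1})\le\xi_t^\top(\theta_t-\theta_{t-1})-\frac{\|\Delta\|_2^2}{32\cE}
=h\,\xi_t^\top(a-\xi_t-\tilde g_t)-\frac{\|\Delta\|_2^2}{32\cE}.
\]
Since $\|a^\out\|_2=\|b\|_2$,
\[
\tfrac14(\Sigma_t-\Sigma_{t-1})=\tfrac h4\big(\|2\xi_t-a\|_2^2-\|a\|_2^2\big)=-h\,\xi_t^\top(a-\xi_t).
\]
Add the three displays and use $3\cE h^2\le1/(64\cE)$. This bounds the left side of the lemma by $h(g_t-\tilde g_t)^\top\xi_t-\|\Delta\|_2^2/(64\cE)$. To finish, write $\xi_t=\xi_{t-1}+\Delta$ and use
\[
h(g_t-\tilde g_t)^\top\Delta\le16\cE h^2\|g_t-\tilde g_t\|_2^2+\|\Delta\|_2^2/(64\cE).\qedhere
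\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dynamics}}

\paragraph{Energy.}
Call step $t$ \emph{good} if $\Psi_0,\dots,\Psi_{t-1}\le\cE$. This is determined before the step. In a good step, \eqref{eq:multipliers} and $\|\nabla\phi_e\|_1\le\phi_e$ give the conditional bounds
\[
\mathbb E\|g_t-\tilde g_t\|_2^2\le\Phi(q_t)\le3\cE,\qquad
\Var(\tilde g_t^\top\xi_{t-1})\le\Phi(q_t)\|\xi_{t-1}\|_\infty^2\le27\cE^3 .
\]
Sum the two error terms of Lemma~\ref{lem:energy} over the good steps. The first sum is a martingale with total variance at most $27\tau h\cE^3\le10^{-3}M^2$. The second is nonnegative with expectation at most $48\tau h\cE^2\le10^{-3}M$. By Doob's and Markov's inequalities, with probability at least $0.99$ all partial sums of both are at most $M$. We assume this from now on.

If steps $1,\dots,t$ are good, it follows that
\[
\Psi_t+\sum_{j\le t}h\,g_j^\top q_j\le3M .
\]
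By convexity $g_j^\top q_j\ge\Phi(q_j)-\Phi(0)\ge-M$, so $\Psi_t\le(3+\tau)M\le\cE$. By induction all steps are good and $\Psi_T\le\cE$. Now (i) follows from $3\cE\le\gamma^2T$ and $3/\tau\le\gamma$.

\paragraph{Averages.}
In line~4 we have $\xi_t=\frac12(a+b^\out)$ and $\mP b=\frac12(a^\out+b)$. Therefore
\[
\xi_t-\mP b=\tfrac12\big((b^\out-b)-(a^\out-a)\big),\qquad
a-\xi_t+(\mI-\mP)b=-\tfrac12\big((b^\out-b)+(a^\out-a)\big).
\]
Let $\beta_t$ be the sum of $hb$ over steps $1,\dots,t$. Summing the second identity and using line~3 gives
\[
\sum_{t\le T}h\tilde g_t=-(\mI-\mP)\beta_T-\tfrac12(Z^a+Z^b)-\theta_T .
\]
Return $\eta=-\big(\frac12(Z^a+Z^b)+\theta_T\big)/\tau$. By \eqref{eq:ex}, $\|\theta_T\|_\infty\le\log_2(2+2\cE)\le9\Lambda$. So $\|\eta\|_\infty\le(4+9\Lambda)/\tau\le\gamma$, which proves (iii).

Let $X_t=\sum_{j\le t}h\xi_j$ and $Y_t=\sum_{j\le t}hq_j$. The first identity and Lemma~\ref{lem:waves} give $\|X_t-\mP\beta_t\|_\infty\le4$ for all $t$. By \eqref{eq:p} we have $p_t=X_t-Y_t$, and therefore
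\[
(1+h)Y_t=Y_{t-1}+h\big(X_t-h(\xi_t-\xi_{t-1})\big).
\]
Define $\bar\beta_0=0$ and $(1+h)\bar\beta_t=\bar\beta_{t-1}+h\beta_t$. As $h\|\xi_t-\xi_{t-1}\|_\infty\le1$, induction shows $\|Y_t-\mP\bar\beta_t\|_\infty\le5$. Return $\hat q=\mP\bar\beta_T/\tau$. This proves (ii).

\paragraph{Complexity.}
By Lemma~\ref{lem:waves}, both $|S|$ and the number of epochs are $\tO(\sqrt M)$. When $v$ becomes fast we compute column $v$ of $\mQ$, so the block $\mQ_{S,S}$ is always known. At the start of each epoch we compute $\mQ a_{\bar S}$ and $\mQ b_{\bar S}$, where the subvectors are padded with zeros. Within the epoch we use
\begin{align*}
a^\out_S&=(\mQ b_{\bar S})_S+\mQ_{S,S}b_S,\\
\|(a^\out-a)_{\bar S}\|_2^2&=\|b\|_2^2-\|a_S^\out\|_2^2-2b^\top\mQ a_{\bar S}+\|a_{\bar S}\|_2^2 .
\end{align*}
These take $O(N+|S|^2)=\tO(M)$ operations per step. The vector $Z^a$ is needed only at the end of an epoch or of the process. There it equals $\mQ\beta_t$ minus the running sum of $ha$. So we use $\tO(\sqrt M)$ products with $\mP$ in total. Line~3 is solved exactly in $\tO(1)$ operations per coordinate, since $|\theta_{t,v}|=O(\Lambda)$.

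It remains to implement line~2. We have $\|q_t-q_{t-1}\|_1=h\|2\xi_{t-1}-\xi_{t-2}-q_t\|_1\le18h\cE$. So entries of $\bar q$ are reset at most $18\tau\cE=\tO(M)$ times overall. Each reset changes at most $M$ of the $\pi_e$, and initializing them all costs $\tO(|E|)$. We keep the terms in $O(\log T)$ arrays, one for each value of $\pi_e$, and sample from each array by geometric jumps. A step then costs $\tO(1)$ plus $\tO(1)$ per sampled term. By \eqref{eq:pi}, the expected number of terms sampled in good steps is at most $54\cE T+2\Lambda|E|/\gamma^2=\tO(M^2+|E|)$. With probability at least $0.99$, the actual number is at most $100$ times this. This proves (iv). \qed

\section{Halving the Duality Gap}\label{sec:step}

This section proves that a centered pair allows a long step. The step also meets prescribed targets $\hat x,\hat s$, in the sense that every entry reaches one of its two targets up to a constant factor.

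\begin{theorem}\label{thm:step}
Let $(x,s)$ be $\mu$-centered with $x_{e,i}\ge2^{-6\Lambda}u_e$ for all $(e,i)$, and put $\Gamma=W\mu$. Let $\hat x,\hat s\ge0$ satisfy $\hat x^\top\hat s\le\Gamma/16$. With high probability one can compute a feasible pair $(x',s')$ such that
\begin{enumerate}[label=(\alph*),nosep]
\item $x'^\top s'\le\Gamma/2$,
\item $x'\ge x/32$ and $s'\ge s/32$,
\item for every $(e,i)$, we have $x'_{e,i}\ge\hat x_{e,i}/4$ or $s'_{e,i}\ge\hat s_{e,i}/4$.
\end{enumerate}
This takes $\tO(n^2)$ operations and $\tO(\sqrt n)$ solves in $\mR^\top\mR$.
\end{theorem}

\subsection{Smoothing the Dual}
Put $\vartheta=\Lambda^{-2}$. For each $(e,i)$, dropping the index, define
\[
\sigma=\vartheta s,\qquad w=xs+\hat x\hat s,\qquad
\chi(\ell)=\frac w\sigma\ex\Big(-\frac\ell\sigma\Big)+\hat x\cdot\max\Big(0,\min\Big(1,2-\frac\ell{\hat s}\Big)\Big),
\]
where the second term of $\chi$ is omitted if $\hat s<\sigma$. The function $\chi$ is continuous and nonincreasing. It is the flow with which we respond to a slack of $\ell$. Let
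\[
\psi(\ell)=2w+x\ell+\int_\ell^\infty\chi .
\]
For $q\in\R^N$ and $\zeta_e\in\R$ define
\[
\ell_{e,i}(q,\zeta_e)=s_{e,i}-\tfrac\vartheta4(\mA q)_{e,i}+\zeta_e,\qquad
\phi_e(q)=\frac1\mu\min_{\zeta_e}\sum_{i=0}^k\psi_{e,i}\big(\ell_{e,i}(q,\zeta_e)\big).
\]
Let $s(q)$ be the vector $\ell$ at minimizing values of the $\zeta_e$, and let $x(q)_{e,i}=\chi_{e,i}(s(q)_{e,i})$. A subscript $e$ selects the $k+1$ entries or rows of edge $e$.

\begin{lemma}\label{lem:smooth}
Each $\phi_e$ is regular, and $\phi_e(q)$, $s(q)_e$ and $x(q)_e$ can be computed in $\tO(1)$ operations. Moreover $\sum_e\phi_e(0)\le8W$, and for every $q$:
\begin{enumerate}[label=(\roman*),nosep]
\item $x(q)\ge0$, the vector $x(q)-x$ is balanced, and $\nabla\phi_e(q)=\frac\vartheta{4\mu}\mA_e^\top(x(q)_e-x_e)$;
\item $s(q)\ge-s/64$ and $x(q)^\top s(q)\le\Gamma/8$;
\item if $\hat s_{e,i}\ge\sigma_{e,i}$ and $s(q)_{e,i}\le\hat s_{e,i}$, then $x(q)_{e,i}\ge\hat x_{e,i}$;
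\item $|(x(q)_e-x_e)^\top s_e|\le\frac{4\mu}\vartheta\phi_e(q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $(e,i)$ and write $t=-\ell/\sigma$. We have $x\sigma\le w/2$. So \eqref{eq:ex} gives $x\ell\ge-\frac w4-\frac w2\Ex(t)$, and hence $\psi\ge w+\frac w2\Ex(t)$. Since $\psi'=x-\chi$, \eqref{eq:ex} also gives
\begin{equation}\label{eq:psi}
\sigma|\psi'|\le w(1+\ex(t))\le4\psi,\qquad 0\le\sigma^2\psi''\le w(\ex'(t)+1)\le4\psi .
\end{equation}
Here we used that $\hat x\sigma\le\hat x\hat s\le w$ whenever the second term of $\chi$ is present.

A value $\zeta_e$ is a minimizer exactly when $\sum_i\chi_{e,i}(\ell_{e,i})=\sum_ix_{e,i}=u_e$. Such a value exists, because the left side decreases continuously from $\infty$ to $0$. At a minimizer each $\chi_{e,i}\le u_e$, so $\ex(t)\le u_e/x_{e,i}\le2^{6\Lambda}$ and $t\le6\Lambda+1$. Hence $s(q)\ge-(6\Lambda+1)\vartheta s\ge-s/64$. The range of $\zeta_e$ on which all $t\le6\Lambda+1$ contains $O(k\Lambda)$ breakpoints of this piecewise linear equation. So we can solve it exactly in $\tO(1)$ operations.

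The function $\phi_e$ is convex, as a partial minimum of a convex function. Change $q$ by $\delta$ and keep $\zeta_e$ fixed. By (D2), $\ell_{e,i}$ moves by at most $\sigma_{e,i}\|\delta\|_\infty/4$. By \eqref{eq:psi}, each $\psi_{e,i}$ grows by a factor at most $e^{\|\delta\|_\infty}$. For $\|\delta\|_\infty\le1$, its second order Taylor remainder is at most $\frac12\cdot12\psi_{e,i}\cdot\|\delta\|_\infty^2/16\le\psi_{e,i}\|\delta\|_\infty^2$. Minimizing over $\zeta_e$ again can only lower the value. This proves both inequalities of regularity, with the vector in (i) in place of the gradient. A convex function with such a quadratic upper bound is differentiable and has this gradient.

Taking $\zeta_e=0$ gives $\mu\sum_e\phi_e(0)\le\sum(2w+xs+2\hat x\hat s)\le8\Gamma$. For all $\ell$ we have $\ell\chi(\ell)\le2\hat x\hat s$, which completes (ii). Item (iii) is immediate from the definition of $\chi$. Item (iv) follows from \eqref{eq:psi}, because $(\chi-x)s=-\sigma\psi'/\vartheta$.
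\end{proof}

\subsection{Proof of Theorem~\ref{thm:step}}
Apply Theorem~\ref{thm:dynamics} to these $\phi_e$, with $L=\operatorname{range}(\mR)$, $M=8W$ and $\gamma=\vartheta/200$. Its hypotheses hold by Lemma~\ref{lem:smooth} and (D2). A product with $\mP=\mR(\mR^\top\mR)^{-1}\mR^\top$ costs one solve and $\tO(n)$ operations. Write $x_t=x(q_t)$ and $s_t=s(q_t)$.

\paragraph{Sampling errors.}
We claim that, with probability at least $0.9$,
\begin{gather}
\Big|\frac1T\sum_t(r_{t,e}-1)\Big|\le\gamma,\qquad
\Big|\frac1T\sum_t(r_{t,e}-1)\mathbf 1[s_{t,e,i}\le\hat s_{e,i}]\Big|\le\gamma\qquad\text{for all }(e,i),\label{eq:conc1}\\
\frac1T\sum_{t:\,\Phi(q_t)\le\gamma^2T}\ \sum_e(r_{t,e}-1)(x_{t,e}-x_e)^\top s_e\le\Gamma/16 .\label{eq:conc2}
\end{gather}
By \eqref{eq:multipliers}, each sum in \eqref{eq:conc1} is a martingale whose increments and conditional variances are at most $\gamma^2T/\Lambda$. Freedman's inequality \cite{Fre75} bounds each failure probability by $2e^{-\Lambda/3}$, and we take a union bound. By \eqref{eq:multipliers} and Lemma~\ref{lem:smooth}(iv), the left side of \eqref{eq:conc2} has mean zero and variance at most $16\mu^2\gamma^2/\vartheta^2=\mu^2/2500$. Chebyshev's inequality and $\Gamma\ge2\mu$ finish the claim.

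With probability at least $0.8$, both the claim and the conclusions of Theorem~\ref{thm:dynamics} hold. We assume this. The sum in \eqref{eq:conc2} then runs over all $t$.

\paragraph{The new flow.}
From the sampled edges we compute
\[
\delta_e=\frac1T\sum_tr_{t,e}(x_{t,e}-x_e),\qquad \tilde x_e=\frac1T\sum_tr_{t,e}x_{t,e}\ge0 .
\]
The vector $\delta$ is balanced, and $\frac1T\sum_t\tilde g_t=\frac\vartheta{4\mu}\mA^\top\delta$. By Theorem~\ref{thm:dynamics}(iii),
\[
\cB^\top\delta=\mR^\top\mA^\top\delta=\mR^\top(4\mu\eta/\vartheta),\qquad \|4\mu\eta/\vartheta\|_\infty\le\mu/50 .
\]
After scaling, (D3) yields a balanced $\delta'$ with $\cB^\top\delta'=\cB^\top\delta$ and $|\delta'|\le x/50$. Put
\[
x'=x+\tfrac{15}{16}(\delta-\delta').
\]
It satisfies the equality constraints. By \eqref{eq:conc1}, $x+\delta-\delta'\ge\tilde x-(\gamma+\frac1{50})x\ge\tilde x-x/32$. Therefore
\begin{equation}\label{eq:xlower}
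x'\ge x/32+\tfrac{15}{16}\tilde x .
\end{equation}

\paragraph{A dual solution.}
Let $\bar s$ and $\bar\zeta$ be the averages of $s_t$ and of the minimizers $\zeta$ over all $t$. Put $\check s_{e,i}=\ell_{e,i}(\hat q,\bar\zeta_e)$. By Theorem~\ref{thm:dynamics}(ii) and (D2), $|\check s-\bar s|\le s/64$. Define
\[
s''=\tfrac1{16}s+\tfrac{15}{16}\check s .
\]
One solve gives $\hat y$ with $\hat q=\mR\hat y$. By (D1), $s''$ is the slack of the potentials $y'=y+\frac{15\vartheta}{64}\hat y$ and some $z''$. Since $s_t\ge\max(s_t,0)-s/64$,
\begin{equation}\label{eq:slower}
s''\ge s/32+\tfrac{15}{16}\cdot\frac1T\sum_t\max(s_t,0).
\end{equation}
So $(x',s'')$ is a feasible pair and satisfies (b).

\paragraph{Targets.}
Fix $(e,i)$ and drop the index. If $\hat s<\sigma$, then $s''\ge s/32\ge\hat s$. If $s_t>\hat s$ in at least half of the steps, then $s''\ge\hat s/4$ by \eqref{eq:slower}. In the remaining case, Lemma~\ref{lem:smooth}(iii) and \eqref{eq:conc1} give $\tilde x\ge(\frac12-\gamma)\hat x$. Then $x'\ge\hat x/4$ by \eqref{eq:xlower}. So $(x',s'')$ satisfies (c).

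\paragraph{Gap.}
Since $(x'-x)^\top(s''-s)=0$,
\[
x'^\top s''=\tfrac1{16}x^\top s+\tfrac{15}{16}\big(x^\top\check s+(\delta-\delta')^\top s\big).
\]
As $x_t-x$ is balanced, Lemma~\ref{lem:smooth}(i) gives $(x_t-x)^\top(s_t-s)=-\mu\,g_t^\top q_t$. Hence
\[
x^\top s_t+(x_t-x)^\top s=x_t^\top s_t+\mu\,g_t^\top q_t .
\]
The average of the right side over $t$ is at most $\Gamma/8+8\gamma\Gamma$, by Lemma~\ref{lem:smooth}(ii) and Theorem~\ref{thm:dynamics}(i). On the left side, replacing $\bar s$ by $\check s$ costs at most $\Gamma/64$. Replacing the average of $x_t-x$ by $\delta$ costs at most $\Gamma/16$, by \eqref{eq:conc2}. Subtracting $\delta'$ costs at most $\Gamma/50$. In total $x^\top\check s+(\delta-\delta')^\top s\le\Gamma/4$, and so $x'^\top s''\le\Gamma/2$.

\paragraph{Output.}
We know $y'$ but not $z''$, because we did not evaluate every edge in every step. We therefore choose each $z'_e$ as large as possible subject to two conditions on the resulting slack. They are $s'_{e,i}\ge s_{e,i}/32$ for all $i$, and $s'_{e,i}\ge\hat s_{e,i}/4$ for all $i$ with $x'_{e,i}<\hat x_{e,i}/4$. The value $z''_e$ meets these conditions, so $s'\le s''$. Thus $(x',s')$ satisfies (a)--(c).

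Feasibility and (a)--(c) can be checked in $\tO(m)$ operations. We stop an attempt if it exceeds the bounds of Theorem~\ref{thm:dynamics}(iv), and we make up to $\Lambda$ independent attempts. \qed

\section{Multi-Commodity Flow Algorithm}\label{sec:algorithm}

It remains to construct dictionaries, to find a first centered pair, and to iterate.

\subsection{Dictionaries from Expanders}
Let $\kappa=\log^{O(1)}n$ be the integer congestion bound of Lemma~\ref{lem:expander}. Suppose that each edge has a \emph{pivot} $i^*(e)\in\{0,\dots,k\}$.

\begin{lemma}\label{lem:layer}
There is an integer $N_0$ with $n\le N_0=\tO(n)$ for which the following holds. Let $I$ be a set of pairs $(e,i)$ with $i\ne i^*(e)$, with capacities $X_{e,i}\in[2^{-6\Lambda},2^{2\Lambda}]$, and let $\nu>0$. With high probability one can compute, in $\tO(n^2)$ operations, a matrix $\mR$ with at most $N_0$ rows and row vectors $\mA_{e,i}$ for $(e,i)\in I$, such that:
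\begin{enumerate}[label=(\roman*),nosep]
\item $\mA_{e,i}\mR y=(\cB y)_{e,i}-(\cB y)_{e,i^*(e)}$. Each $\mA_{e,i}$ has two nonzero entries, each column is used by at most $2n$ edges, and (D4) holds.
\item The norms $\rho_{e,i}=\|\mA_{e,i}\|_1$ satisfy $\sum_{(e,i)\in I}X_{e,i}\rho_{e,i}\le2\nu N_0$.
\item Given $\eta$ with $\|\eta\|_\infty\le\nu/(2\kappa)$, one can compute in $\tO(n^2)$ operations a balanced $\delta$ with $\cB^\top\delta=\mR^\top\eta$. It satisfies $|\delta_{e,i}|\le X_{e,i}$ on $I$, and its other non-pivot entries are zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Group the pairs $(e,i)\in I$ by $i$, by $i^*(e)$ and by $\lfloor\log_2X_{e,i}\rfloor$. There are $O(k^2\Lambda)$ groups, and each is a subgraph. Partition each group into clusters by Lemma~\ref{lem:expander}. Let $N_0=O(k^2\Lambda n\log n)$ bound the sum of the vertex counts of all clusters.

Consider a cluster $\cC$ with commodity $i$, pivot $i^*$ and capacities in $[u_\cC,2u_\cC)$. Put $y^\cC=y_i-y_{i^*}$. A bar denotes the mean over the vertices of $\cC$, weighted by $\deg_\cC$. For each vertex $v$ of $\cC$, define one row of $\mR$ by
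\[
(\mR y)_{\cC,v}=\frac{y^\cC_v-\overline{y^\cC}}{\rho_{\cC,v}},\qquad\text{where }\rho_{\cC,v}=\frac\nu{u_\cC\deg_\cC(v)} .
\]
For an edge $e$ of $\cC$ with head $v$ and tail $v'$,
\[
(\cB y)_{e,i}-(\cB y)_{e,i^*}=y^\cC_v-y^\cC_{v'}=\rho_{\cC,v}(\mR y)_{\cC,v}-\rho_{\cC,v'}(\mR y)_{\cC,v'} .
\]
This defines $\mA_{e,i}$. Products with $\mR$ or $\mR^\top$ need one weighted sum per cluster, so (i) holds. The edges of $\cC$ contribute at most $2u_\cC\sum_v\deg_\cC(v)\rho_{\cC,v}=2\nu|V(\cC)|$ to the sum in (ii).

For (iii), write
\[
\eta^\top\mR y=\sum_\cC(d^\cC)^\top y^\cC,\qquad\text{where } d^\cC_v=\frac{u_\cC}\nu\deg_\cC(v)\big(\eta_{\cC,v}-\overline{\eta_\cC}\big).
\]
The demand $d^\cC$ sums to zero, and $|d_v^\cC|\le u_\cC\deg_\cC(v)/\kappa$. By Lemma~\ref{lem:expander}, it is routed in $\cC$ by a signed flow $\varphi$ with $|\varphi_e|\le u_\cC$. Add $\varphi_e$ to $\delta_{e,i}$ and subtract it from $\delta_{e,i^*}$. After doing this for all clusters, $\delta^\top\cB y=\eta^\top\mR y$ for every $y$.
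\end{proof}

We can now fix the parameters
\begin{equation}\label{eq:W}
J=7\Lambda,\qquad W=2^{15}(k+1)^2J^3\kappa N_0=\tO(n).
\end{equation}

\begin{theorem}\label{thm:phase}
Let $(x,s)$ be $\mu$-centered, with $x_{e,i}\ge2^{-6\Lambda}u_e$ for all $(e,i)$. With high probability one can compute a $(\mu/2)$-centered pair $(x',s')$ with $x'\ge x/32$ in $\tO(n^2)$ operations.
\end{theorem}
\begin{proof}
Let $\Gamma=W\mu$ and $\nu=\Gamma/(512JN_0)$. Choose as pivot $i^*(e)$ an index that maximizes $x_{e,i}$. Initially $I$ contains all non-pivot pairs and $X=x$. For $j=1,\dots,J$, do the following.
\begin{enumerate}[nosep]
\item Apply Lemma~\ref{lem:layer} to $I,X,\nu$. This gives $\mR^{(j)}$, $\mA^{(j)}$ and $\rho^{(j)}$.
\item Set $\hat x=4X$ and $\hat s=4J\rho^{(j)}$ on $I$, and zero elsewhere. Then $\hat x^\top\hat s\le32J\nu N_0=\Gamma/16$. Apply Theorem~\ref{thm:step} to the \emph{original} pair $(x,s)$ with these targets, and call the result $(x^{(j)},s^{(j)})$.
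\item \emph{Retire} from $I$ each pair with $s^{(j)}_{e,i}\ge J\rho_{e,i}^{(j)}$. Set $X\leftarrow X+x^{(j)}$.
\end{enumerate}
Throughout, $2^{-6\Lambda}u_e\le X_{e,i}\le(J+1)u_e$, so Lemma~\ref{lem:layer} applies. By Theorem~\ref{thm:step}(c), a pair that stays in $I$ has $x^{(j)}_{e,i}\ge X_{e,i}$, so its capacity at least doubles. Since $2^{J-6\Lambda}>J+1$, every pair is retired in one of the $J$ rounds.

Let $(x',s')$ be the average of the $J$ pairs. On feasible pairs the gap is an affine function of $(x,y,z)$, so $x'^\top s'\le W\mu/2$. Also $x'\ge x/32$ and $s'>0$.

For the new dictionary, stack $\mR^{(1)},\dots,\mR^{(J)}$, which gives at most $JN_0\le W$ rows. If $(e,i)$ was retired in round $j$, its row of the new $\mA$ is $\mA^{(j)}_{e,i}$, padded with zeros. The pivot rows are zero. Then (D1) and (D4) hold. So does (D2), since $s'_{e,i}\ge s^{(j)}_{e,i}/J\ge\rho^{(j)}_{e,i}$.

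For (D3), first let $\|\eta\|_\infty\le\nu/(2\kappa)$, and add the $J$ vectors from Lemma~\ref{lem:layer}(iii). In every round $X\le x+Jx'\le2Jx'$. So the sum $\delta$ has $|\delta_{e,i}|\le2J^2x'_{e,i}$ for non-pivot $i$. As $\delta$ is balanced,
\[
|\delta_{e,i^*(e)}|\le2J^2u_e\le2J^2(k+1)x_{e,i^*(e)}\le64J^2(k+1)x'_{e,i^*(e)} .
\]
By scaling, (D3) holds for all $\eta$ with
\[
\|\eta\|_\infty\le\frac\nu{128(k+1)J^2\kappa}=\frac{W\mu}{2^{16}(k+1)J^3\kappa N_0},
\]
and this is at least $\mu/2$ by \eqref{eq:W}.

The $J$ calls make $\tO(\sqrt n)$ solves in total, all in the matrix $\mR^\top\mR$ of the original dictionary. By (D4) and Lemma~\ref{lem:krylov}, these cost $\tO(n^2)+\tO(\sqrt n)\cdot\tO(n^{3/2})=\tO(n^2)$ operations.
\end{proof}

\subsection{Initial Point}\label{sec:initial}
We use the standard star construction, as in \cite{BZ23}. Let $m_0$ be the number of edges of the input. Add a root $v_0$ with edges to and from every vertex. The new edges have capacity $u^*=4k(k+1)nU$, and cost $C^*=(2m_0CU+1)/\epsilon$ for each commodity $i\ge1$. The optimum does not increase.

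\begin{lemma}\label{lem:initial}
With high probability one can compute, in $\tO(n^2)$ operations, a $\mu_0$-centered pair for the new instance with $W\mu_0\le2^\Lambda\epsilon$ and $x_{e,i}\ge u_e/(2(k+1))$ for all $(e,i)$.
\end{lemma}
\begin{proof}
Start with $x_{e,i}=u_e/(k+1)$ everywhere. Each commodity then misses its demand at each vertex of $V$ by at most $2nU$. Correct this by adding flow on one of the two new edges at that vertex, and lower $x_{e,0}$ accordingly. It drops by at most $2knU=u^*/(2(k+1))$, so $x$ is feasible and has the stated lower bound.

Apply Lemma~\ref{lem:layer} with all pivots $0$, with all non-pivot pairs, with $X=x$ and with $\nu=C^*\sum_eu_e$. Let the pivot rows of $\mA$ be zero. Put $\rho_e=\max_{i\ge1}\rho_{e,i}$, $y=0$ and $z_e=-C^*-\rho_e$. Then $\rho_e\le s_{e,i}\le\rho_e+2C^*$, so (D1), (D2) and (D4) hold. Moreover
\[
x^\top s\le2\nu+\sum_eu_e\rho_e\le2\nu+4(k+1)\nu N_0\le6(k+1)\nu N_0 .
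\]
Let $\mu_0=\nu/(4(k+1)\kappa)$. For $\|\eta\|_\infty\le\mu_0$, Lemma~\ref{lem:layer}(iii) and scaling give $|\delta_{e,i}|\le x_{e,i}/(2(k+1))$ for $i\ge1$. Hence $|\delta_{e,0}|\le u_e/(2(k+1))\le x_{e,0}$, which is (D3). By \eqref{eq:W}, $x^\top s\le W\mu_0$. Finally, $W\mu_0/\epsilon$ is bounded by a fixed polynomial in the parameters, so it is at most $2^\Lambda$.
\end{proof}

\subsection{Proof of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:mincost}]
Start from Lemma~\ref{lem:initial} and apply Theorem~\ref{thm:phase} $\Lambda$ times. Its hypothesis holds throughout, because $x_{e,i}\ge32^{-\Lambda}u_e/(2(k+1))\ge2^{-6\Lambda}u_e$. The total cost is $\tO(n^2)$. There are only polynomially many randomized calls, so with high probability all of them succeed. The final gap is at most $2^{-\Lambda}W\mu_0\le\epsilon$.

Let $f_i$ be the restriction of commodity $i$ to the original edges. Let $F$ be the total flow of commodities $1,\dots,k$ on the new edges. The capacities are respected, and
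\[
\sum_ic_i^\top f_i+C^*F\le\OPT+\epsilon .
\]
This gives the bound on the cost. Both $\OPT$ and $\sum_ic_i^\top f_i$ lie in $[-m_0CU,m_0CU]$, so $F\le(2m_0CU+1)/C^*=\epsilon$. Each new edge has one endpoint in $V$, and hence $\sum_i\|\mB^\top f_i-d_i\|_1\le F\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:throughput}]
For each commodity $i$, add a return path from its sink to its source through a new vertex, with capacity $m_0U$. The first edge of this path costs $-1$ for commodity $i$ and $+1$ for the other commodities. All other costs and all demands are zero. If the maximum throughput is $F^*$, the minimum cost is at most $-F^*$. Apply Theorem~\ref{thm:mincost} with error $\epsilon/3$.

For the analysis, decompose each $f_i$ into simple cycles and simple paths, where the paths of all commodities have total value at most $\epsilon/3$. Every path or cycle costs at least $-1$. A cycle of commodity $i$ has negative cost only if it consists of its own return path and a source-sink path in $G$. So $G$ has source-sink flows, bounded by $f_1,\dots,f_k$ respectively, of total value at least $F^*-2\epsilon/3$.

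Round each $f_i$ down to multiples of $\epsilon/(3km_0)$, and compute a maximum flow in $G$ with these capacities. By \cite{BLL21}, each of these $k$ computations takes $\tO(m_0+n^{1.5})$ time. The rounding loses at most $\epsilon/3$ in total, and the $k$ flows together respect the capacities $u$.
\end{proof}

\appendix
\section{Expanders and Repeated Linear Systems}\label{sec:appendix}

\begin{lemma}\label{lem:expander}
There is an integer $\kappa=\log^{O(1)}n$ for which the following holds. The edges of any subgraph can be partitioned into clusters with $\sum_\cC|V(\cC)|=O(n\log n)$, with high probability and in $\tO(n^2)$ operations. In each cluster, any demand $d$ with $\sum_vd_v=0$ and $|d_v|\le\deg_\cC(v)$ can be routed, in $\tO(|E(\cC)|)$ operations, by a signed flow with entries at most $\kappa$ in absolute value.
\end{lemma}
\begin{proof}
Split the edges into two simple graphs according to their direction, and then ignore directions. Saranurak and Wang \cite[Theorem 1.2]{SW19} show the following for a graph with $m'$ edges and a parameter $\alpha$. In time $O(m'\log^4m'/\alpha)$, with high probability, one can partition the vertices into parts that induce subgraphs of conductance at least $\alpha$, with $O(\alpha m'\log^3m')$ edges between parts. Choose $\alpha=\Theta(1/\log^3n)$ so that at most half of the edges run between parts. The parts that contain an edge become clusters, and we repeat on the remaining edges. When at most $n$ edges remain, each becomes its own cluster. There are $O(\log n)$ rounds, each with vertex-disjoint clusters.

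Let $\mB_\cC$ and $\mD$ be the incidence and degree matrices of a cluster. Starting from $d^{(0)}=d$, send the flow $\varphi^{(j)}=\frac12\mB_\cC\mD^{-1}d^{(j)}$ and put $d^{(j+1)}=d^{(j)}-\mB_\cC^\top\varphi^{(j)}$. This is the lazy random walk, so $\|\mD^{-1}d^{(j)}\|_\infty\le1$ and $\|\varphi^{(j)}\|_\infty\le1$ for all $j$. By Cheeger's inequality, $\|\mD^{-1/2}d^{(j)}\|_2$ shrinks by a factor $1-\Omega(\alpha^2)$ in each step. After $O(\alpha^{-2}\log n)$ steps we have $\|d^{(j)}\|_1\le1$, and we route the rest on a spanning tree.
\end{proof}

The next lemma is a direct consequence of the work of Eberly et al.

\begin{lemma}[\cite{EGG07}]\label{lem:krylov}
Let $\mM\in\R^{kn\times kn}$ be symmetric positive definite, and suppose that a product with $\mM$ takes $\tO(n)$ operations. With high probability, after $\tO(n^2)$ operations of preprocessing, every system in $\mM$ can be solved exactly in $\tO(n^{3/2})$ operations.
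\end{lemma}
\begin{proof}
Pad $\mM$ with an identity block to dimension $\ell^2$, where $\ell=\lceil\sqrt{kn}\rceil$. Let $\mU$ be a stack of $\ell$ copies of $\mI_\ell$. Let $\mD$ be diagonal with $\ell$ parameters, each repeated $\ell$ times consecutively. Put $\mM'=\mD\mM\mD$ and $\mK=[\mU,\mM'\mU,\dots,\mM'^{\ell-1}\mU]$. We use two results from \cite{EGG07}.
\begin{itemize}[nosep]
\item If the leading minors of $\mM$ of orders $\ell,2\ell,\dots,\ell^2$ are nonzero, then $\det\mK$ is a nonzero polynomial in the parameters (Theorem 2.1 there).
\item The inverse of a nonsingular block Hankel matrix with $\ell\times\ell$ blocks, each of size $\ell\times\ell$, can be written using a constant number of products of triangular block Hankel and block Toeplitz matrices. These can be computed in $\ell^4\log^{O(1)}\ell$ operations (the off-diagonal inverse formula in the appendix there).
\end{itemize}
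The minors of $\mM$ are positive, and $\det\mK$ has degree at most $2\ell^3$. So $\mK$ is invertible with high probability if the parameters are random integers in $[1,2^\Lambda]$. Then $\mH=\mK^\top\mM'\mK$ is a nonsingular block Hankel matrix, and $\mM^{-1}=\mD\mK\mH^{-1}\mK^\top\mD$.

The blocks $\mU^\top\mM'^j\mU$ of $\mH$, for $j<2\ell$, are computed with $O(\ell^2)$ products of $\mM$ with a vector and $O(\ell^4)$ other operations. So preprocessing costs $\tO(n^2)$. Applying $\mK$ by Horner's rule, or applying $\mK^\top$, takes $\ell$ products with $\mM$ and $O(\ell^3)$ other operations. Applying $\mH^{-1}$ takes $O(\ell^2)$ multiplications of polynomials of degree $O(\ell)$. So a solve costs $\tO(n^{3/2})$.
\end{proof}

\end{document}
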